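\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{coroa}{Corollary A}
\newtheorem*{corob}{Corollary B}
\newtheorem*{coroc}{Corollary C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\tr}{tr}
\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\str}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\newword}[1]{\textbf{\emph{#1}}}

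\title{On the normality of higher secant varieties of Du Val surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

We prove that all higher secant varieties of a projective surface with Du Val singularities are normal, and have determinantal ideals, once the embedding is positive enough. This carries a theory developed for smooth complex varieties over to canonical surfaces, and to positive characteristic.

Let $X\subset \PP(H^0(X,L))$ be a projective variety over an algebraically closed field $\kk$, embedded by a very ample line bundle $L$. We write
$$\sigma_r=\sigma_r(X,L)\subset \PP(H^0(X,L))$$
for the closure of the union of the spans of $r$ points of $X$. Building on the geometry of Bertram \cite{B} and Vermeire \cite{V}, Ullery \cite{U} proved that $\sigma_2$ is normal when $X$ is smooth and $L$ is positive enough. Chou and Song \cite{CS} then determined when its singularities are rational. All $\sigma_r$ were treated by Ein, Niu and Park \cite{ENP} for smooth curves, and by Choi, Lacini, Park and Sheridan \cite{CLPS} for smooth surfaces. In these two cases Agostini and Park \cite{AP} showed that the ideal of $\sigma_r$ is generated by minors, as Eisenbud, Koh and Stillman \cite{EKS} had conjectured for curves. These theorems all assume characteristic zero.

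Singular points of $X$ can destroy this picture. The determinantal statement fails for singular curves \cite{BGL}. For a general projective scheme, the minors are only known to cut out a set, the cactus variety, which may be larger than $\sigma_r$ \cite{BBF}. One may hope that nothing goes wrong for the singularities of canonical models, and we show that for surfaces this is so.

Here are three consequences of the main theorem. In each, $r$ is fixed first. A statement holds for \newword{sufficiently ample} $L$ if there is an ample $L_0$ such that it holds whenever $L\otimes L_0^{-1}$ is nef.

\begin{coroa}
Let $X$ be a normal projective surface with at most rational double points, in characteristic $0$ or at least $7$, or a smooth projective surface in any characteristic. If $L$ is sufficiently ample, then $\sigma_r(X,L)$ is normal and projectively normal.
\end{coroa}

For example, this applies to the image of any complex surface of general type under a high pluricanonical map. We can also say when the singularities are rational:

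\begin{corob}
In Corollary A, suppose that the characteristic is zero and $r\geq 2$. Then $\sigma_r$ has rational singularities if and only if $H^1(\str_X)=H^2(\str_X)=0$. In that case its affine cone has rational singularities, so $\sigma_r$ is arithmetically Cohen--Macaulay.
\end{corob}

Finally, a secant variety acquires no extra components, embedded or otherwise, when the surface acquires double points or is reduced modulo a prime:

\begin{coroc}
Let $\mathcal X$ be a flat projective scheme over a discrete valuation ring, whose geometric fibers are surfaces as in Corollary A. Embed it by a high power of an ample line bundle. Then the $r$-th secant variety of the special fiber is the flat limit of that of the generic fiber, and the two have the same Hilbert function.
\end{coroc}

The main theorem requires two definitions. A surface $X$ is \newword{tame Du Val} if each of its complete local rings at closed points has the form $\kk[[a,b]]^\Gamma$, where $\Gamma\subset SL_2$ is a finite linearly reductive subgroup scheme, possibly trivial. In characteristic $0$ or at least $7$, every rational double point has this form \cite{Has}, \cite{LS}. Next, if $L=L_1\otimes L_2$, the \newword{catalecticant} of $(L_1,L_2)$ is the matrix of linear forms $(s_it_j)$, where $s_i$ and $t_j$ are bases of $H^0(L_1)$ and $H^0(L_2)$.

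\begin{thmd}
Let $X$ be a tame Du Val projective surface over an algebraically closed field of any characteristic, and let $r\geq 1$. If $L_1$ and $L_2$ are sufficiently ample and $L=L_1\otimes L_2$, then:
\begin{enumerate}
\item the homogeneous coordinate ring of $\sigma_r(X,L)$ is a normal domain, of Castelnuovo--Mumford regularity at most $3r$;
\item the homogeneous ideal of $\sigma_r(X,L)$ is generated by the $(r+1)\times(r+1)$ minors of the catalecticant of $(L_1,L_2)$.
\end{enumerate}
\end{thmd}

Part (2) is false for log terminal surfaces, already for $r=2$; see section 3. We have not been able to decide whether normality holds for them. We also give no effective bound on $L$, and say nothing about higher syzygies.

The secant bundle, its boundary divisor, and the passage to vanishing on a symmetric product are taken from \cite{ENP} and \cite{CLPS}. Filtrations of symmetric powers of tautological bundles go back to Scala \cite{Sc}. What is needed in addition is a version of Haiman's vanishing and generation theorems \cite{Hai} which holds at a Du Val point and in every characteristic. This is Proposition \ref{local}. Its proof starts from the quiver description of Hilbert schemes \cite{N}, which was used in \cite{CGGS} and \cite{CY} to study Hilbert schemes of complex Du Val surfaces. We combine that description with the weight argument of Teleman \cite{T} and Halpern-Leistner \cite{HL}, the theory of good filtrations, and the description of semi-invariants of quivers in \cite{DZ}.

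\section{The geometry of the higher secant varieties}

Unless otherwise stated, $X$ is a tame Du Val projective surface. The first definitions also make sense for quasi-projective surfaces.

Let $Y_r=X^{(r)}$ be the symmetric product, a normal variety. It is covered by the affine open sets $X_0^{(r)}$, where $X_0\subset X$ is an affine open set on which finitely many given line bundles are trivial. In particular $L^{\boxtimes r}$ descends to a line bundle $L_{(r)}$ on $Y_r$, which is ample or nef if $L$ is.

Let $H_r$ be the normalization of the closure in $\Hilb^r(X)$ of the locus of $r$ distinct smooth points. The Hilbert--Chow morphism
$$h:H_r\to Y_r$$
is projective and birational. Let $E_L$ be the tautological bundle on $H_r$, with fiber $H^0(L|_\xi)$ at $\xi$. A section $f$ of $L$ gives a section $\bar f$ of $E_L$. Put
$$B=E_{\str_X},\qquad D=\det B,\qquad\text{so that}\qquad \det E_L=D\otimes h^*L_{(r)}.$$

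Set $V=H^0(L)$. Consider the normal variety
$$T_r=\Spec_{H_r}\Sym E_L,$$
whose points are the pairs $(\xi,\phi)$ with $\phi\in H^0(L|_\xi)^*$. If $L$ separates subschemes of length $r$, then $T_r$ is closed in $H_r\times V^*$, and so maps properly onto the affine cone over $\sigma_r$. When $\xi$ consists of distinct smooth points $z_1,\dots,z_r$, we write $\phi=\phi_1+\dots+\phi_r$ with $\phi_i\in L^*|_{z_i}$. Functions on $T_r$ are determined by their values at such points.

Now let $L=L_1\otimes L_2$, and put
$$A=\det E_{L_1}\otimes\det E_{L_2}=D^2\otimes h^*L_{(r)}.$$
The determinant of the pairing $(s,t)\mapsto \phi(st)$ is a map $\Delta:A\to\str_{T_r}$, of degree $r$ in $\phi$. It turns decomposable sections into catalecticant minors:
\begin{equation}\label{minor}
\Delta\big((\bar s_1\wedge\dots\wedge \bar s_r)\otimes(\bar t_1\wedge\dots\wedge \bar t_r)\big)=\det\big(\phi(s_it_j)\big).
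\end{equation}
Let $Z_r\subset T_r$ be the divisor of $\Delta$. To understand it we need the local structure of $h$.

Recall that an \'etale map of surfaces induces an \'etale map of symmetric products near any cycle on whose support it is injective. Over such a neighborhood, the Hilbert schemes and their universal families correspond by base change. Let $\sum r_jz_j\in Y_r$, with the $z_j$ distinct. By Artin approximation \cite{Ar}, $(X,z_j)$ has a common \'etale neighborhood with $(Q_j,0)$, where $Q_j=\mathbb A^2/\Gamma_j$. Hence, \'etale locally at this cycle, $h$ is the map
\begin{equation}\label{product}
\prod_j H_{r_j}(Q_j)\to\prod_j Q_j^{(r_j)},
\end{equation}
and the universal family is the disjoint union of those of the factors. In particular, $B$ is the direct sum of their tautological bundles.

We therefore fix $Q=\mathbb A^2/\Gamma$. Let $W=\langle a,b\rangle$ be the space of linear forms on $\mathbb A^2$, and let $U$ be the sum of $r$ copies of the regular representation of $\Gamma$. Then $W\otimes U\cong U^{\oplus 2}$. Decompose $U=\bigoplus_i U_i\otimes\rho_i$, where the $\rho_i$ are the irreducible representations and $\rho_0$ is trivial. Thus $U_0=U^\Gamma$ has dimension $r$. Put
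$$G=\prod_i GL(U_i),\qquad \g=\End_\Gamma(U),\qquad \M=\Hom_\Gamma(W\otimes U,U)\oplus U_0\oplus U_0^*.$$
A point of $\M$ is a triple $(x,v,w)$, where $x=(x_1,x_2)$ is a pair of endomorphisms of $U$. As $\Gamma\subset SL_2$, we have the moment map
$$\mu:\M\to\g,\qquad \mu(x,v,w)=[x_1,x_2]+vw.$$
Let $\M^s$ be the open set on which $v$ generates $U$ under $x_1,x_2$. Let $\cH$ be the scheme of $\Gamma$-stable ideals $I\subset\kk[a,b]$ with $\kk[a,b]/I\cong U$. The next lemma is well known over $\mathbb C$; see \cite{N}.

\begin{lem}\label{model}
\begin{enumerate}
\item The map $\mu$ is smooth on $\M^s$. The covector $w$ vanishes on $\M^s\cap\mu^{-1}(0)$, and this scheme is a $G$-torsor over $\cH$. Hence $\cH$ is smooth of dimension $2r$.
\item The rule $I\mapsto I^\Gamma$ gives a proper birational map $\pi:\cH^\circ\to H_r(Q)$ from a connected component $\cH^\circ$ of $\cH$. The bundle $\pi^*B$ is associated to the $G$-module $U_0$.
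\item The fiber of $H_r(Q)\to Q^{(r)}$ over $r\cdot 0$ has dimension at most $r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) First forget $\Gamma$. An endomorphism of $U$ which is trace-orthogonal to the image of $d\mu$ commutes with $x_1,x_2$ and kills $v$, so it is zero. Thus $d\mu$ is surjective, and it remains so on $\Gamma$-invariants.

If $\mu=0$, then $[x_1,x_2]$ has rank at most one, so $x_1$ and $x_2$ are simultaneously triangular in some basis \cite{G}. Then $vw$ is strictly triangular, and $wf(x)v=\tr(f(x)vw)=0$ for every word $f$. Hence $w=0$ at every point of the reduced scheme $\M^s\cap\mu^{-1}(0)$. This scheme therefore parametrizes commuting pairs with a cyclic vector, that is, ideals $I\in\cH$ together with an equivariant isomorphism $\kk[a,b]/I\cong U$. Finally, $\dim \M=2\dim G+2r$.

(2) The map $\cH\to\Hilb^r(Q)$ is proper, because $\cH$ is closed in the relative Quot scheme of the finite modules $\kk[a,b]/J\kk[a,b]$, for $J\in\Hilb^r(Q)$. The stabilizer in $SL_2$ of a nonzero vector is unipotent, so $\Gamma$ acts freely on $\mathbb A^2\setminus 0$. By descent, the map is an isomorphism over the subschemes of $Q\setminus 0$. Take for $\cH^\circ$ the component containing the reduced ones. Being smooth, it maps to the normalization $H_r(Q)$.

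(3) Scalar multiplication on $\M$ induces an action of $\mathbb G_m$ on $\cH$. The symplectic form for which $\mu$ is the moment map has weight $2$, and induces a nondegenerate pairing on each tangent space of $\cH$. So at a fixed point the weights $j$ and $2-j$ have the same multiplicity, and at most $r$ weights are $\leq 0$. By \cite{BB}, the set of points having a limit as $t\to\infty$ has dimension at most $r$. The fiber of $\cH^\circ$ over $r\cdot 0$ is complete and $\mathbb G_m$-stable, so it lies in this set.
\end{proof}

\begin{lem}\label{divisor}
The divisor $Z_r$ is reduced and irreducible. It is the closure of the locus $\phi_r=0$.
\end{lem}

\begin{proof}
Over the ordered $r$-tuples of distinct smooth points, $\Delta$ is a unit times $\phi_1\cdots\phi_r$. So it suffices to show that $Z_r$ does not contain the preimage of a divisor of $H_r$. If $\xi$ is Gorenstein, then the pairing $\phi(st)$ is nondegenerate for some $\phi$. Thus we need only check that the non-Gorenstein locus has codimension at least two in $H_r$.

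By \eqref{product}, it is enough to consider, for each $k$, the non-Gorenstein schemes in $H_k$ supported at one point. Here $k\geq 3$. We apply Lemma \ref{model}(3). Those supported at one of the finitely many singular points form a family of dimension at most $k\leq 2k-2$. Those supported at a variable smooth point form a family of dimension at most $k+2$, which is at most $2k-2$ if $k\geq4$. If $k=3$, the only one at a given smooth point is defined by the square of the maximal ideal, so the family has dimension $2$.
\end{proof}

Since $T_r$ is normal, so is the ring $H^0(\str_{T_r})=\bigoplus_t H^0(\Sym^tE_L)$. Our plan is to show that this ring is generated by $V$, by filtering it according to the number of the $\phi_i$ which are nonzero.

\section{Proof of the main theorem}

We first work with $Q=\mathbb A^2/\Gamma$. Fix $\ell,m\geq 0$, and put
$$F=\Sym^\ell U_0\otimes(\det U_0)^{m}.$$
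The following lemma says that, for the terms of the Koszul complex of $\mu$, equivariant cohomology does not see the complement of $\M^s$.

\begin{lem}\label{unstable}
For all $i$ and $j$, restriction gives an isomorphism
$$H^j\big(G,\ \kk[\M]\otimes\wedge^i\g^*\otimes F\big)\cong H^j_G\big(\M^s,\ \str\otimes\wedge^i\g^*\otimes F\big).$$
\end{lem}

\begin{proof}
Let $\M^{(d)}$ be the open set on which the subspace generated by $v$ has dimension at least $d$. These sets decrease from $\M$ to $\M^s$. It suffices to show, for $d<\dim U$, that the equivariant cohomology of $\M^{(d)}$ with supports in $\M^{(d)}\setminus\M^{(d+1)}$ vanishes.

Fix a decomposition $U=U'\oplus U''$ of $\Gamma$-modules with $\dim U'=d$. Let $P\subset G$ be the stabilizer of $U'$. Let $\lambda:\mathbb G_m\to G$ act with weight $0$ on $U'$ and weight $-1$ on $U''$. The part $\M_{\geq0}$ of $\M$ of nonnegative weight consists of the triples with $v\in U'$ and $U'$ stable under $x$. Put $\Omega=\M_{\geq0}\cap\M^{(d)}$. This is the set on which $v$ generates $U'$, so it is the preimage of an open subset of the weight zero part $\M_0$.

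The map $G\times^P\M_{\geq0}\to\M$ is proper. Over $\M^{(d)}$ it is a monomorphism, since by Nakayama's lemma an $x$-stable subbundle of rank $d$ containing $v$ is generated by $v$. Hence $\Xi=G\times^P\Omega$ is a smooth closed subvariety of $\M^{(d)}$. The set $\M^{(d)}\setminus\M^{(d+1)}$ is the disjoint union of these subvarieties, one for each isomorphism type of $U'$, and we treat them separately.

Let $\nu$ be the normal bundle of $\Xi$. On $\Omega$ it is a quotient of the trivial bundle with fiber $\M_{-1}$. Its rank is
$$c=\dim\Hom_\Gamma(W\otimes U',U'')+\dim (U'')^\Gamma-e,\qquad\text{where } e=\dim\Hom_\Gamma(U',U'').$$
We claim that $c>e$. Let $d_i=\dim\rho_i$, and let $m_{ij}$ be the multiplicity of $\rho_j$ in $W\otimes\rho_i$. Then $m_{ij}=m_{ji}$ and $\sum_jm_{ij}d_j=2d_i$. Let $n_i$ be the multiplicity of $\rho_i$ in $U''$. Using $W\otimes U\cong U^{\oplus2}$, we get
$$c-e=n_0+2\sum_in_i^2-\sum_{i,j}m_{ij}n_in_j
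=n_0+\frac12\sum_{i,j}m_{ij}d_id_j\Big(\frac{n_i}{d_i}-\frac{n_j}{d_j}\Big)^2.$$
The McKay graph $(m_{ij})$ is connected. So the last sum vanishes only if $(n_i)$ is proportional to $(d_i)$, and then $n_0>0$ because $U''\neq0$. This proves the claim.

The only nonzero local cohomology sheaf of $\str$ along $\Xi$ has an increasing filtration with quotients $\det\nu\otimes(\Sym^n\nu^*)^*$, $n\geq0$. It is therefore enough to show that the $P$-modules
\begin{equation}\label{pmod}
H^q\big(\Omega,\ \det\nu\otimes(\Sym^n\nu^*)^*\big)\otimes\wedge^i\g^*\otimes F
\end{equation}
have no $P$-cohomology. Compute $H^q$ using the preimages of affine open subsets of $\M_0$. Functions on these have $\lambda$-weights $\leq0$, so the first factor has weights $\leq -c$. The weights of $\wedge^i\g^*$ are at most $e$, and those of $F$ are at most $0$. Thus all weights of \eqref{pmod} are negative.

The coordinate ring of the unipotent radical $P_u$ has weights $\leq0$. By the Hochschild complex, the $P_u$-cohomology of \eqref{pmod} again has only negative weights. Since $\lambda$ is central in $P/P_u$, the $P$-cohomology vanishes.
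\end{proof}

Next we list the equivariant maps $\M\to F$. Note that $\M$ is the space of representations of a quiver. Its vertices carry the spaces $U_i$ and one more space $U_\infty=\kk$, and its arrows are $v$, $w$ and the components of $x$. Below, $f$ and $f_j$ denote linear combinations of paths from $0$ to $0$ in the components of $x$, including the empty path.

\begin{lem}\label{covariants}
The $\kk[\M]^G$-module $(\kk[\M]\otimes F)^G$ is generated by products of $\ell$ vectors $fv$ and $m$ determinants $f_1v\wedge\dots\wedge f_rv$.
\end{lem}

Here and in the next proposition we use some standard facts about good filtrations \cite[II.4]{J}. A $G$-module with a good filtration has no higher cohomology, and a tensor product of such modules has a good filtration. The module $F$ has one. So do $\kk[\M]$ and $\Sym\g^*$, by the Cauchy filtration \cite{ABW}. So does the kernel of $U_0^{\otimes\ell}\to\Sym^\ell U_0$, because a good filtration can be ordered with the factor of highest weight on top. In characteristic zero every module has a good filtration.

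\begin{proof}
By these facts, every element of $(\kk[\M]\otimes F)^G$ lifts to an equivariant map with values in $U_0^{\otimes\ell}\otimes(\det U_0)^m$. Add $\ell$ arrows $u_1,\dots,u_\ell\in U_0^*$ to the quiver. The lift becomes a semi-invariant which is linear in each $u_j$. Its weight is $m$ at the vertex $0$, $-mr$ at the vertex $\infty$, and zero elsewhere.

Domokos and Zubkov \cite{DZ} proved that, over any infinite field, the semi-invariants of any quiver are spanned by determinants of square block matrices
$$\Phi:\bigoplus_iU_i^{\oplus p_i}\to\bigoplus_iU_i^{\oplus q_i}$$
whose blocks are linear combinations of arrows and identity maps. The weight of $\det\Phi$ at the vertex $i$ is $q_i-p_i$. So, with $\mathbf U=\bigoplus_{i\neq\infty}U_i^{\oplus p_i}$ and $q=q_\infty$, the matrices that concern us have the form
$$\Phi=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}:\ \mathbf U\oplus\kk^{q+mr}\to \mathbf U\oplus\big(U_0^{\oplus m}\oplus\kk^{q}\big).$$
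Now $\det\Phi$ is the constant term of the polynomial in $s$
$$\det\begin{pmatrix}s+\alpha&\beta\\ \gamma&\delta\end{pmatrix}
=\det(s+\alpha)\,\det\Big(\delta-\sum_{n\geq0}(-1)^ns^{-n-1}\gamma\alpha^n\beta\Big).$$
The coefficients of $\det(s+\alpha)$ lie in $\kk[\M]^G$. Each column of the last matrix consists of $m$ vectors and $q$ scalars, all of them series in $s^{-1}$. The coefficients of the vectors have the form $fv$. The coefficients of the scalars are sums of constants, terms $wfv$ and terms $u_jfv$. Apply Laplace expansion along the $m$ blocks of $r$ rows, and take the part which is linear in each $u_j$. As $wfv\in\kk[\M]^G$, the lemma follows.
\end{proof}

We now return to $X$, and prove the local statement on which everything else rests. For the complex affine plane it is a consequence of Haiman's theorems \cite{Hai}.

\begin{prop}\label{local}
Let $\ell,m\geq0$.
\begin{enumerate}
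\item $R^ih_*(\Sym^\ell B\otimes D^m)=0$ for $i>0$.
\item Let $X_0=\Spec\Lambda$ be open in $X$. Over $X_0^{(r)}$, the sheaf $h_*(\Sym^\ell B\otimes D^m)$ is generated by products of $\ell$ sections $\bar f$ and $m$ sections $\bar f_1\wedge\dots\wedge\bar f_r$, with $f,f_j\in\Lambda$. If $m\geq1$, these products span its space of sections over $\kk$.
\item In characteristic zero, $H_r$ has rational singularities.
\end{enumerate}
\end{prop}

\begin{proof}
The map $\Lambda^{\otimes r}\to H^0(D)$ given by the wedge product is linear over $\str(X_0^{(r)})$, as one checks at reduced subschemes. So the last sentence of (2) follows from the one before it.

We first treat $Q$ in place of $X$ and $X_0$. We claim that, for any $G$-module $C$ with a good filtration,
\begin{equation}\label{gfd}
H^j(G,\wedge^i\g^*\otimes C)=0\qquad\text{for } j\geq\max(i,1).
\end{equation}
This is clear for $i=0$. For $i\geq1$, use the exact complex
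$$0\to\wedge^i\g^*\to\wedge^{i-1}\g^*\otimes\g^*\to\dots\to\Sym^i\g^*\to0.$$
It reduces \eqref{gfd} to the vanishing of $H^{j-n+1}(G,\wedge^{i-n}\g^*\otimes\Sym^n\g^*\otimes C)$ for $1\leq n\leq i$. That holds by induction on $i$.

By Lemma \ref{model}(1), the Koszul complex of $\mu$ is a resolution on $\M^s$. Write $\cF$ for the bundle on $\cH$ associated to $F$. Lemma \ref{unstable} gives a spectral sequence
$$E_1^{-i,j}=H^j\big(G,\kk[\M]\otimes\wedge^i\g^*\otimes F\big)\Longrightarrow H^{j-i}(\cH,\cF).$$
By \eqref{gfd}, the only nonzero term with $j\geq i$ is $E_1^{0,0}$. Thus $\cF$ has no higher cohomology, and
\begin{equation}\label{onto}
(\kk[\M]\otimes F)^G\to H^0(\cH,\cF)
\end{equation}
is surjective. The same then holds on the connected component $\cH^\circ$.

The variety $H_r(Q)$ is projective over the affine variety $Q^{(r)}$, and $D$ is ample on it. Taking $\ell=0$ and $m\gg0$, we conclude that $R^i\pi_*\str=0$ for $i>0$. This gives (3) for $Q$, and the projection formula gives (1).

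Elements of $\kk[\M]^G$ restrict to $H^0(\str_{\cH^\circ})$, which is $\str(Q^{(r)})$ since $Q^{(r)}$ is normal. A path of length $n$ from $0$ to $0$ acts through a $\Gamma$-invariant element of $W^{\otimes n}$. So on $\cH$ each vector $fv$ is the class of a $\Gamma$-invariant polynomial. Now (2) for $Q$ follows from \eqref{onto} and Lemma \ref{covariants}.

For $X$ we use \eqref{product}. On the product, $\Sym^\ell B\otimes D^m$ is the direct sum of the external products of the bundles $\Sym^{\ell_j}B_j\otimes D_j^m$ with $\sum\ell_j=\ell$. The K\"unneth formula gives (1) and (3). It also shows that multiplication
$$(h_*B)^{\otimes(\ell+mr)}\to h_*(\Sym^\ell B\otimes D^m)$$
is surjective. It remains to see that $\Lambda$ generates $h_*B$ over $X_0^{(r)}$. If $\mathcal Z\subset X\times H_r$ is the universal family, this amounts to the surjectivity of $\str_{X\times Y_r}\to(1\times h)_*\str_{\mathcal Z}$. The question is \'etale local on $X\times Y_r$. At the point $(z_j,\sum r_iz_i)$, it reduces by \eqref{product} to the same question for $Q_j$, which is the case $\ell=1$, $m=0$ proved above.
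\end{proof}

Locally on $Y_r$, the bundles $E_L$ and $A$ are isomorphic to $B$ and $D^2$, so the proposition applies to them as well. Define graded sheaves on $Y_r$ by
$$\cR_r=h_*\Sym E_L,\qquad \cN_r=h_*(\Sym E_L\otimes A),$$
with $\cR_0=\cN_0=\kk$. By Lemma \ref{divisor} and the normality of $T_r$, the map $\Delta$ identifies $\cN_r(-r)$ with the ideal of functions in $\cR_r$ which vanish when $\phi_r=0$. For $0\leq k\leq r$, let $a_k:Y_k\times Y_{r-k}\to Y_r$ be the addition of cycles, a finite map.

\begin{lem}\label{filtration}
Put $\cK_0=\cR_r$ and $\cK_{r+1}=0$. For $1\leq k\leq r$, let $\cK_k\subset\cR_r$ be the ideal of functions which vanish when $\phi_k=\dots=\phi_r=0$. Then setting $\phi_{k+1}=\dots=\phi_r=0$ gives isomorphisms
$$\cK_k/\cK_{k+1}\cong a_{k*}\big(\cN_k(-k)\boxtimes\str_{Y_{r-k}}\big),\qquad 0\leq k\leq r.$$
\end{lem}

\begin{proof}
The case $k=0$ is clear, so let $k\geq1$. We work over $X_0^{(r)}$, where $L_1$ and $L_2$ are trivial on $X_0=\Spec\Lambda$. By Proposition \ref{local}(2), the algebra $\cR_r$ is generated over $\str_{Y_r}$ by the functions $\phi(f)=\sum_i\phi_if(z_i)$. Hence the substitution defines a homomorphism
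$$\theta:\cR_r\to a_{k*}(\cR_k\boxtimes\str_{Y_{r-k}}),$$
with kernel $\cK_{k+1}$. A function in $\theta(\cK_k)$ vanishes on the reduced divisor $Z_k\times Y_{r-k}$ of the normal variety $T_k\times Y_{r-k}$. So it lies in $\cN_k(-k)\boxtimes\str$.

Conversely, by Proposition \ref{local}(2) and \eqref{minor}, the sections of $\cN_k(-k)$ are spanned by the functions
$$\det\big(\phi(s_it_j)\big)_{1\leq i,j\leq k}\cdot\phi(f_1)\cdots\phi(f_\ell),\qquad s_i,t_j,f_n\in\Lambda.$$
The same formula defines a section of $\cR_r$. It lies in $\cK_k$, because the matrix has rank less than $k$ when fewer than $k$ of the $\phi_i$ are nonzero. Thus $\theta(\cK_k)$ contains $\cN_k(-k)\boxtimes1$.

To finish, it is enough to see that $\str(X_0^{(k)}\times X_0^{(r-k)})$ is generated by its subrings $\str(X_0^{(k)})$ and $\str(X_0^{(r)})$. As $\kk$ is infinite, $\str(X_0^{(r-k)})$ is spanned by the functions $\prod_{i>k}f(z_i)$. Such a function is a coefficient of the power series
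$$\prod_{i\leq r}\big(1+tf(z_i)\big)\Big/\prod_{i\leq k}\big(1+tf(z_i)\big).\qedhere$$
\end{proof}

Positivity enters only now. Let $S=\Sym V$. Let $I_k\subset S$ be the ideal of $\sigma_k$, with $I_0=(V)$. Let $J_k\subset I_{k-1}$ be the ideal of $k\times k$ minors of the catalecticant. Finally, put $N_k=H^0(Y_k,\cN_k)$, a graded $S$-module.

\begin{lem}\label{global}
Fix $k\geq1$. If $L_1$ and $L_2$ are sufficiently ample, then:
\begin{enumerate}
\item $H^i(Y_k,\cN_k)=0$ for $i>0$;
\item the $S$-module $N_k$ is generated by the image of $\wedge^kH^0(L_1)\otimes\wedge^kH^0(L_2)$;
\item $N_k$ has regularity at most $2k$.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove (1) and (2) in one degree $\ell$. Let $\mathcal Z^\ell\subset X^\ell\times H_k$ be the $\ell$-fold fiber power of the universal family. Push its structure sheaf forward to $Y_\ell\times H_k$ and take coinvariants for the symmetric group. Then tensor with $D^2$ and push forward to $Y_\ell\times Y_k$. The result is a coherent sheaf $\mathcal G_\ell$ which does not depend on $L$. Its support is finite over $Y_k$, and the direct image of
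$$\mathcal G_\ell\otimes\big(L_{(\ell)}\boxtimes L_{(k)}\big)$$
on $Y_k$ is the degree $\ell$ part of $\cN_k$.

Use the diagonal of $Y_k$ to regard $\mathcal G_\ell$ as a sheaf on $Y_\ell\times Y_k\times Y_k$, and let $\Pi$ be the quotient map from $X^\ell\times X^k\times X^k$ to this variety. Forming one symmetric product and two wedge products defines a map of coherent sheaves
$$\Pi_*\str\to\mathcal G_\ell.$$
It is surjective by Proposition \ref{local}(2). Twist it by $L_{(\ell)}\boxtimes(L_1)_{(k)}\boxtimes(L_2)_{(k)}$. Fujita's theorem \cite{F}, which holds in every characteristic, says that a sufficiently ample twist of a given coherent sheaf has no higher cohomology. Applied to $\mathcal G_\ell$, it gives (1) in degree $\ell$. Applied to the kernel of our map, it shows that
$$V^{\otimes\ell}\otimes H^0(L_1)^{\otimes k}\otimes H^0(L_2)^{\otimes k}\to (N_k)_\ell$$
is surjective, which is (2) in degree $\ell$.

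Take $L_1$ and $L_2$ so ample that this holds for $0\leq\ell\leq2k$, and that $V$ generates $E_L$. On $\PP(E_L)$, which has dimension $3k-1$, we then have
\begin{equation}\label{van}
H^i\big(\PP(E_L),A(\ell)\big)=0\qquad\text{for } i>0
\end{equation}
whenever $-k<\ell\leq2k$. For $\ell\geq0$ this uses Proposition \ref{local}(1). For $-k<\ell<0$ it holds because the fibers are $\PP^{k-1}$. In particular $H^i(A(2k-i))=0$ for all $i>0$.

Mumford's argument with the Koszul complex of $V\otimes\str\to\str(1)$ now shows that \eqref{van} holds for all $\ell>-k$, and that $V\otimes H^0(A(\ell))\to H^0(A(\ell+1))$ is surjective for $\ell\geq2k$. This proves (1) and (2) in all degrees.

Let $\tau:\PP(E_L)\to\PP(V)$ be the natural map. By \eqref{van} for $\ell\gg0$, we have $R^i\tau_*A=0$ for $i>0$. So the sheaf $\tau_*A$ is $2k$-regular. Since $N_k=\bigoplus_{\ell\geq0}H^0(\tau_*A(\ell))$, this gives (3).
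\end{proof}

The theorem follows by putting the last two lemmas together.

\begin{proof}[Proof of Theorem D]
Take $L_1$ and $L_2$ so ample that Lemma \ref{global} holds for all $k\leq3r+1$. The map $S\to H^0(\cR_r)=H^0(\str_{T_r})$ has kernel $I_r$. By Lemma \ref{filtration} and the equality $H^0(\str_{Y_{r-k}})=\kk$, we have exact sequences
$$0\to H^0(\cK_{k+1})\to H^0(\cK_k)\to N_k(-k),\qquad 0\leq k\leq r.$$
For $k\geq1$, the ideal $J_k$ maps into $H^0(\cK_k)$. It maps onto $N_k(-k)$, by Lemma \ref{global}(2) and \eqref{minor}. For $k=0$, the constants map onto $N_0=\kk$. Descending induction on $k$ shows that $H^0(\cK_k)$ lies in the image of $S$. Therefore
\begin{equation}\label{ring}
S/I_r=H^0(\str_{T_r}),
\end{equation}
which is a normal domain.

The same argument applies with any $k\leq3r+1$ in place of $r$. The last nonzero step of the filtration is then $I_{k-1}/I_k$, and we obtain
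\begin{equation}\label{step}
I_{k-1}/I_k\cong N_k(-k),\qquad I_{k-1}=J_k+I_k.
\end{equation}
Thus $S/I_r$ is an iterated extension of the modules $N_k(-k)$ with $k\leq r$. By Lemma \ref{global}(3), its regularity is at most $3r$. This proves (1).

It follows that $I_r$ is generated in degrees at most $3r+1$. Since the ideals $J_k$ decrease, \eqref{step} gives
$$I_r=J_{r+1}+I_{3r+1}.$$
But $I_n$ contains no nonzero form of degree at most $n$. Indeed, choose coordinates whose coordinate points lie on $X$. A monomial of degree at most $n$ involves at most $n$ variables, and the corresponding coordinate subspace lies in $\sigma_n$. So no such monomial occurs in an element of $I_n$. Hence $I_r$ and $J_{r+1}$ agree in degrees at most $3r+1$, which proves (2).
\end{proof}

\section{Corollaries}

We now deduce the three statements from the introduction.

\begin{proof}[Proof of Corollary A]
The surface is tame Du Val by \cite{Has}, \cite{LS}. Let $L_0$ be an ample bundle such that Theorem D holds whenever both $L_i\otimes L_0^{-1}$ are nef. If $L\otimes L_0^{-2}$ is nef, apply the theorem with $L_1=L_0$ and $L_2=L\otimes L_0^{-1}$.
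\end{proof}

From here on we also take $L$ to separate any $2r$ points. Then $T_r\to V^*$ is injective on the open set where $\xi$ consists of distinct smooth points and all $\phi_i\neq0$. By \eqref{ring}, it is a proper birational map onto the affine cone over $\sigma_r$. In particular, this cone has dimension $3r$.

\begin{proof}[Proof of Corollary B]
By Proposition \ref{local}(3), both $T_r$ and $\PP(E_L)$ have rational singularities.

Suppose that $\str_X$ has no higher cohomology. Then neither has $\str_{Y_j}$, since $H^i(\str_{Y_j})$ is a summand of $H^i(\str_{X^j})$. By Lemmas \ref{filtration} and \ref{global}(1) and the K\"unneth formula, $\cR_r$ has no higher cohomology. Proposition \ref{local}(1) then gives $H^i(\str_{T_r})=0$ for $i>0$. So the affine cone has rational singularities. It is therefore Cohen--Macaulay, and $\sigma_r$ has rational singularities.

Conversely, let $0\neq\eta\in H^i(\str_X)$ with $i>0$. The sum of the pullbacks of $\eta$ to $X^r$ is a class on $Y_r$. Let $\eta'$ be its pullback to $\PP(E_L)$. Fix distinct smooth points $z_1,\dots,z_{r-1}$ and nonzero $\phi_1,\dots,\phi_{r-1}$, and let $z_r$ vary with $\phi_r=0$. This gives a morphism from a smooth projective model $\widetilde X\to X$ into a single fiber of $\tau:\PP(E_L)\to\sigma_r$. The class $\eta'$ restricts to the pullback of $\eta$ to $\widetilde X$, which is nonzero because $X$ has rational singularities. Hence $R^i\tau_*\str\neq0$, and the singularities of $\sigma_r$ are not rational.
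\end{proof}

\begin{proof}[Proof of Corollary C]
Write the embedding bundle as $L_1\otimes L_2$, where both factors are high powers of the given ample bundle. We may assume that their modules of sections, and that of their product, are free and commute with base change. We may also assume that Theorem D holds on both geometric fibers.

Let $C$ be the quotient of the polynomial ring over the base by the $(r+1)\times(r+1)$ minors of the catalecticant. By Theorem D, the two fibers of $C$ are the coordinate rings of the two secant varieties. Thus both are domains of dimension $3r$. Let $C'$ be the quotient of $C$ by its torsion. It is flat, so its special fiber has dimension $3r$. That fiber is a quotient of the special fiber of $C$, and hence equals it. As $C'$ is flat, the torsion of $C$ vanishes modulo the uniformizer. By Nakayama's lemma in each degree, it is zero. So every graded piece of $C$ is free, as required.
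\end{proof}

The Du Val condition cannot simply be replaced by ``log terminal''. Suppose that $X$ has a point isomorphic to the vertex of the cone over the rational normal quartic. Its embedded Zariski tangent space is a $\PP^5$. Every point of this $\PP^5$ lies in the span of a subscheme of length two, so all $3\times3$ catalecticant minors vanish on it. However, $\sigma_2$ is irreducible of dimension $5$ and is not a linear space, so it does not contain this $\PP^5$. Thus Theorem D(2) fails, even as a statement about sets. This example does not bear on Theorem D(1), which leaves the following open.

\begin{quest}
Let $X$ be a complex projective surface with log terminal singularities. For every $r$, is $\sigma_r(X,L)$ normal when $L$ is sufficiently ample?
\end{quest}

\begin{thebibliography}{99}

\bibitem{AP} D. Agostini and J. Park, \emph{Determinantal ideals of secant varieties}, preprint, 2025.

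\bibitem{ABW} K. Akin, D. Buchsbaum and J. Weyman, \emph{Schur functors and Schur complexes}, Adv. Math. 44 (1982).

\bibitem{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem{B} A. Bertram, \emph{Moduli of rank-2 vector bundles, theta divisors, and the geometry of curves in projective space}, J. Differential Geom. 35 (1992).

\bibitem{BB} A. Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).

\bibitem{BBF} W. Buczy\'nska, J. Buczy\'nski and {\L}. Farnik, \emph{Cactus varieties of sufficiently ample embeddings of projective schemes have determinantal equations}, preprint, 2024.

\bibitem{BGL} J. Buczy\'nski, A. Ginensky and J. M. Landsberg, \emph{Determinantal equations for secant varieties and the Eisenbud--Koh--Stillman conjecture}, J. London Math. Soc. 88 (2013).

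\bibitem{CLPS} D. Choi, J. Lacini, J. Park and J. Sheridan, \emph{Singularities and syzygies of secant varieties of smooth projective varieties}, arXiv:2502.19703.

\bibitem{CS} C.-C. Chou and L. Song, \emph{Singularities of secant varieties}, Int. Math. Res. Not. (2018).

\bibitem{CGGS} A. Craw, S. Gammelgaard, \'A. Gyenge and B. Szendr\H{o}i, \emph{Punctual Hilbert schemes for Kleinian singularities as quiver varieties}, Algebr. Geom. 8 (2021).

\bibitem{CY} A. Craw and R. Yamagishi, \emph{Hilbert schemes of points on canonical surfaces}, arXiv:2607.08913.

\bibitem{DZ} M. Domokos and A. N. Zubkov, \emph{Semi-invariants of quivers as determinants}, Transform. Groups 6 (2001).

\bibitem{ENP} L. Ein, W. Niu and J. Park, \emph{Singularities and syzygies of secant varieties of nonsingular projective curves}, Invent. Math. 222 (2020).

\bibitem{EKS} D. Eisenbud, J. Koh and M. Stillman, \emph{Determinantal equations for curves of high degree}, Amer. J. Math. 110 (1988).

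\bibitem{F} T. Fujita, \emph{Vanishing theorems for semipositive line bundles}, in Algebraic Geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983.

\bibitem{G} R. Guralnick, \emph{A note on pairs of matrices with rank one commutator}, Linear and Multilinear Algebra 8 (1979).

\bibitem{Hai} M. Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. 149 (2002).

\bibitem{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem{Has} M. Hashimoto, \emph{Classification of the linearly reductive finite subgroup schemes of $SL_2$}, Acta Math. Vietnam. 40 (2015).

\bibitem{J} J. C. Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{LS} C. Liedtke and M. Satriano, \emph{On the birational nature of lifting}, Adv. Math. 254 (2014).

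\bibitem{N} H. Nakajima, \emph{Lectures on Hilbert Schemes of Points on Surfaces}, Amer. Math. Soc., 1999.

\bibitem{Sc} L. Scala, \emph{Notes on symmetric powers of tautological bundles on Hilbert schemes of points on a surface}, preprint, 2015.

\bibitem{T} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

\bibitem{U} B. Ullery, \emph{On the normality of secant varieties}, Adv. Math. 288 (2016).

\bibitem{V} P. Vermeire, \emph{Some results on secant varieties leading to a geometric flip construction}, Compositio Math. 125 (2001).

\end{thebibliography}

\end{document}
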